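\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}{\langle F_z,F_{z'}\rangle}

\begin{document}

\title{Radial Fourier multipliers in the Stein--Tomas range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Cladek's theorems on radial Fourier multipliers in $\R^3$ and $\R^4$, with larger ranges of exponents. Let $m$ be a radial multiplier supported in an annulus, with kernel in $L^p(\R^d)$. We show that $T_m$ is of restricted strong type $(p,p)$ if $d=3$ and $1<p<\frac43$, and is bounded on $L^p$ if $d\ge4$ and $1<p<\frac{2d+2}{d+3}$. One argument covers all dimensions. In place of estimates for multiple intersections of annuli, it groups the radii into blocks of equal cardinality and counts.
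\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $m$ be a bounded, measurable, radial function on $\R^d$ which vanishes outside $\{1/2<|\xi|<2\}$, and put
\[
K=\mathcal{F}^{-1}[m],\qquad T_mf=K*f.
\]
If $T_m$ is bounded on $L^p$, then $K\in L^p$: apply $T_m$ to a Schwartz function whose Fourier transform equals $1$ on the annulus. We are concerned with the converse. Garrig\'os and Seeger \cite{gs} proved it for $T_m$ acting on radial functions, in the optimal range $1<p<\frac{2d}{d+1}$. For general functions the first result is due to Heo, Nazarov and Seeger \cite{hns}.

\begin{oldthm}\label{A}
If $d\ge4$, $1<p<\frac{2d-2}{d+1}$ and $K\in L^p(\R^d)$, then $T_m$ is bounded on $L^p(\R^d)$.
\end{oldthm}

The following possibility was raised in \cite{hns} and stated as a conjecture in \cite{cladek}.

\begin{conjecture}
The conclusion of Theorem \ref{A} holds for all $d\ge2$ and $1<p<\frac{2d}{d+1}$.
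\end{conjecture}

Cladek \cite{cladek} obtained the first result in three dimensions and went beyond the exponent $6/5$ in four.

\begin{oldthm}\label{B}
If $d=3$ and $1<p<\frac{13}{12}$, then $\|K*f\|_p\lesssim\|K\|_p\|f\|_{L^{p,1}}$. If $d=4$ and $1<p<\frac{36}{29}$, then $\|K*f\|_p\lesssim\|K\|_p\|f\|_p$.
\end{oldthm}

We will prove the two theorems below. They contain Theorems \ref{A} and \ref{B}; in $\R^4$ the range is $1<p<\frac{10}{7}$.

\begin{theorem}\label{thm3}
Let $d=3$ and $1<p<\frac43$. If $K\in L^p(\R^3)$, then $T_m$ is of restricted strong type $(p,p)$, with
\[
\|K*f\|_{L^p(\R^3)}\lesssim_p\|K\|_{L^p(\R^3)}\|f\|_{L^{p,1}(\R^3)}.
\]
\end{theorem}

\begin{remark}\label{rem}
In the same range we also obtain $\|K*f\|_p\lesssim\|K\|_{L^{p,1}}\|f\|_p$. As in \cite{cladek}, the three-dimensional estimate with $L^p$ norms on both factors is not reached.
\end{remark}

\begin{theorem}\label{thm4}
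Let $d\ge4$ and $1<p<\frac{2d+2}{d+3}$. Then $T_m$ is bounded on $L^p(\R^d)$ if and only if $K\in L^p(\R^d)$, and
\[
\|K*f\|_{L^p(\R^d)}\lesssim_{p,d}\|K\|_{L^p(\R^d)}\|f\|_{L^p(\R^d)}.
\]
\end{theorem}

In both theorems the upper limit is the Stein--Tomas exponent. Sufficient conditions in this range were known in terms of the Besov regularity of $m$; see \cite{lrs}. Proofs of the related local smoothing conjecture, which allows an arbitrarily small loss of derivatives, have recently been announced \cite{oai1,oai2}. We use neither restriction nor local smoothing estimates. The only input beyond basic real analysis is the classical asymptotic formula \eqref{asymp} for the Fourier transform of the sphere.

The framework is that of \cite{hns}. The discretization into spheres, the trade between support size and $L^2$ norm, the covering argument, the summation over level sets and the bounds for well separated spheres when $d\ge4$ all come from there. From \cite{cladek} we take three ideas: to use the oscillation in the scalar products, to observe that in a product set of given density many radii force few centers, and to split a level set into products at a cost charged to the higher level sets.

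In \cite{cladek} the complementary case of few radii is treated by incidence bounds derived from triple intersections of annuli. Our main point is that this case requires no geometry. Let $d=3$, and consider a product set of centers and radii with at most $us$ elements in each box of size $s$. Any $n$ radii, however far apart, can be summed in $L^2$ at the cost of a factor $n$. If two radii at distance $s$ have $n$ others between them, there are only $O(us/n)$ centers within distance $s$ of a given one. Each of these carries $O(1)$ spheres tangent to a given sphere, and a tangency has relative size $1/s$, so the cost is $u/n$. A doubling argument sums the scales $s$, and $n=u^{1/2}$ gives the exponent $4/3$. A second simplification is to count the higher level sets in the density itself, after which the products making up a level set separate by residue classes.

Section \ref{prelim} reduces both theorems to a single $L^2$ inequality, which is proved in Section \ref{L2sec}.

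\section{Preliminaries and reductions}\label{prelim}

From now on $d\ge3$, and we write
\[
\gamma=\frac{d-1}{2},\qquad p_d=\frac{2d+2}{d+3}.
\]
Implicit constants depend only on $d$ and the Lebesgue exponents.

\subsection*{Discretization}
Fix a nonzero radial $\phi\in C_c^\infty(\R^d)$ with $\phi\ge0$, supported in $\{|x|\le1/4\}$, and let $\psi=\Delta^{2d}\phi$. Then $\widehat\psi(\xi)=|\xi|^{4d}\widehat\phi(\xi)$, which is positive for $0<|\xi|\le4$. Fix $\tau\in[0,1)$, on which no constant will depend, and set
\[
\cR=\{1+\tau,2+\tau,\dots\},\qquad \cR_k=\cR\cap[2^k,2^{k+1}),\quad k\ge0.
\]
Points of $\Z^d\times\cR$ are always written $z=(y,r)$, $z'=(y',r')$, and we put $|z-z'|=\max(|y-y'|,|r-r'|)$. With $\sigma_r$ the surface measure on $\{|x|=r\}$, the function
\[
F_z=F_{y,r}=\psi*\sigma_r(\cdot-y)
\]
is supported where $\big||x-y|-r\big|\le1/4$. Given coefficients $c(z)$ and a finite set $S$, let
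\[
G_S=\sum_{z\in S}c(z)F_z,\qquad \mu(S)=\sum_{z\in S}r^{d-1}.
\]
Clearly $|\{G_S\ne0\}|\lesssim\mu(S)$.

\subsection*{The discretized $L^p$ inequality}
Both theorems will be deduced from the following statement.

\begin{proposition}\label{main}
Let $a:\cR\to[0,\infty)$ and $b:\Z^d\to[0,\infty)$ be finitely supported. If $d=3$, assume that one of them takes at most one nonzero value. If $|c(y,r)|\le a(r)b(y)$ and $1<p<p_d$, then
\[
\Big\|\sum_z c(z)F_z\Big\|_p^p\lesssim\sum_{y,r}a(r)^pb(y)^pr^{d-1}.
\]
\end{proposition}

After rounding up, we may assume that the nonzero values of $a$ and $b$ are powers of $2$. For $j\in\Z$ define
\[
\cE^j=\{z:a(r)b(y)=2^j\},\qquad W_j=\sum_{l\ge j}2^{l-j}\mu(\cE^l).
\]

\subsection*{Density decomposition}
For $z$ with $r\in\cR_k$, consider the boxes
\[
Q(z,s)=\{z'\in\Z^d\times\cR_k:|z'-z|\le s\}.
\]
We give a box $Q$ the weight
\[
w_j(Q)=\sum_{l\ge j}2^{l-j}\,\#(\cE^l\cap Q).
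\]
Let $u\ge2$. A point $z\in\cE^j$ with $r\in\cR_k$ is called \emph{sparse} if
\begin{equation}\label{sparse}
w_j(Q(z,s))\le us\qquad\text{for all }1\le s\le2^{k+3},
\end{equation}
and \emph{dense} otherwise. Let $S^j(u)$ be the set of sparse points and $D^j(u)$ the set of dense points.

\subsection*{Support size and $L^2$ estimates}
The dense points produce a function with small support, and the sparse points one with small $L^2$ norm.

\begin{lemma}\label{supp}
$|\{G_{D^j(u)}\ne0\}|\lesssim u^{-1}W_j$.
\end{lemma}

\begin{proof}
For each dense $z$ choose $s_z$ violating \eqref{sparse}. Go through the dense points in order of decreasing $s_z$, and keep $z$ if $Q(z,s_z)$ is disjoint from the boxes already kept. Every dense $z'$ then lies in $Q(z,2s_z)$ for some kept $z$. In that case $F_{z'}$ is supported in the set $\{x:||x-y|-r|\le5s_z\}$. If $r\in\cR_k$, then $s_z\le2^{k+3}$, so this set has measure
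\[
\lesssim2^{k(d-1)}s_z\le u^{-1}2^{k(d-1)}w_j(Q(z,s_z)).
\]
Now sum over the kept boxes, which are disjoint.
\end{proof}

\begin{lemma}\label{L2}
$\|G_{S^j(u)}\|_2^2\lesssim2^{2j}u^{\frac2{d+1}}(\log u)^2\mu(\cE^j)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{main} given Lemma \ref{L2}]
Fix $q\in(p,p_d)$, so that $q+\frac{2q}{d+1}<2$, and write $G_j=G_{\cE^j}$. For $t\ge2$, Chebyshev's inequality and the two lemmas with $u=t^q$ give
\[
|\{|G_j|>2^jt\}|\lesssim\big(u^{-1}+t^{-2}u^{\frac2{d+1}}(\log u)^2\big)W_j\lesssim t^{-q}W_j.
\]
Since $|\{G_j\ne0\}|\lesssim W_j$, the left side is $\lesssim\min(1,t^{-q})W_j$ for every $t>0$.

Choose $\epsilon>0$ with $(1-\epsilon)q>p$, and let $A=\sum_{n\in\Z}2^{-\epsilon|n|}$. Wherever $|\sum_jG_j|>A2^h$, we have $|G_j|>2^{h-\epsilon|h-j|}$ for some $j$. Summing over $h\in\Z$ and putting $n=h-j$, we obtain
\[
\Big\|\sum_jG_j\Big\|_p^p\lesssim\sum_j2^{jp}W_j\sum_{n\in\Z}2^{np}\min\big(1,2^{-q(n-\epsilon|n|)}\big)\lesssim\sum_j2^{jp}W_j.
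\]
As $p>1$, the last sum is $\lesssim\sum_l2^{lp}\mu(\cE^l)$, which is the required bound.
\end{proof}

\subsection*{Return to multipliers}
We now deduce Theorems \ref{thm3} and \ref{thm4} and Remark \ref{rem}. Choose a Schwartz function $\eta$ with $\widehat\eta\,\widehat\psi=1$ on $\{1/2\le|\xi|\le2\}$. Then $K=\eta*\psi*K$, so it is enough to estimate $\psi*K*f$. The part of $K$ in the unit ball has $L^1$ norm $\lesssim\|K\|_p$ and is handled by Young's inequality. By a limiting argument we may therefore take $f$ bounded with compact support, and replace $K$ by its restriction $H=h(|\cdot|)$ to $\{1\le|x|\le T\}$, provided the bounds are uniform in $T$.

Suppose that $|h|\le a$ on $[1,\infty)$ and $|f|\le b$ on $\R^d$, where $a$ and $b$ are bounded with bounded support. If $d=3$, suppose also that one of them is a multiple of a characteristic function. In polar coordinates,
\[
\psi*H*f=\int_{[0,1)^d}\int_0^1\sum_{y\in\Z^d}\,\sum_{r=1+\tau,2+\tau,\dots}h(r)f(y+v)F_{y,r}(\cdot-v)\,d\tau\,dv.
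\]
Minkowski's inequality, Proposition \ref{main} for fixed $(v,\tau)$, and H\"older's inequality in $(v,\tau)$ yield
\[
\|\psi*H*f\|_p\lesssim\Big(\int_1^\infty a(r)^pr^{d-1}\,dr\Big)^{1/p}\|b\|_p.
\]
For $d\ge4$, the choice $a=|h|$, $b=|f|$ proves Theorem \ref{thm4}. For $d=3$, let $E_j=\{2^{j-1}<|f|\le2^j\}$ and apply the estimate to $f\chi_{E_j}$, with $a=|h|$ and $b=2^j\chi_{E_j}$. Since $\sum_j2^j|E_j|^{1/p}\lesssim\|f\|_{L^{p,1}}$, Theorem \ref{thm3} follows. Decomposing $h$ instead of $f$ gives Remark \ref{rem}.

\section{Proof of the $L^2$ inequality}\label{L2sec}

Only Lemma \ref{L2} is left to prove.

\subsection*{Estimates for scalar products}
Let $\omega(v)=(1+|v|)^{-d-2}$. The first estimate below is used in \cite{hns}. The second is a form of a bound noted in \cite[\S3]{hns} and exploited in \cite{cladek}.

\begin{lemma}\label{scalar}
For $r\in\cR$ and finitely many coefficients $c_y$,
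\begin{equation}\label{onerad}
\Big\|\sum_{y\in\Z^d}c_yF_{y,r}\Big\|_2^2\lesssim r^{d-1}\sum_y|c_y|^2.
\end{equation}
For all $z,z'$,
\begin{equation}\label{cone}
|\ip|\lesssim(rr')^\gamma\sum_{t\in\{|r-r'|,\,r+r'\}}(1+t)^{-\gamma}\,\omega(|y-y'|-t).
\end{equation}
\end{lemma}

\begin{proof}
We have $\widehat{\sigma_r}(\xi)=r^{d-1}B(r|\xi|)$, where by stationary phase (see \cite[\S1.2]{sogge})
\begin{equation}\label{asymp}
B(t)=\sum_\pm e^{\pm it}\beta_\pm(t),\qquad|\beta_\pm^{(l)}(t)|\lesssim_l(1+t)^{-\gamma-l}\qquad(t\ge0,\ l\ge0).
\end{equation}
Hence $|\widehat{F_{0,r}}(\xi)|\lesssim r^\gamma(1+|\xi|)^{-d}$. Since $\sum_yc_ye^{-iy\cdot\xi}$ is periodic, \eqref{onerad} follows from the theorems of Plancherel and Parseval.

In polar coordinates, $\ip$ is a constant multiple of
\[
(rr')^{d-1}\int_0^\infty B(r\rho)B(r'\rho)B(|y-y'|\rho)\,|\widehat\psi(\rho e_1)|^2\rho^{d-1}\,d\rho.
\]
Inserting \eqref{asymp} gives eight integrals, with phases $\rho\Phi$ where $\Phi=\pm|y-y'|\pm r\pm r'$. For $x\ge0$,
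\[
|\partial_\rho^l[\beta_\pm(x\rho)]|\lesssim_l(1+x)^{-\gamma}(1+1/\rho)^{\gamma+l}.
\]
The factor $|\widehat\psi|^2$ decays rapidly and vanishes to order $8d$ at the origin, so we can integrate by parts $2d+2$ times with no boundary terms. Each of the eight contributions is therefore
\[
\lesssim(rr')^\gamma(1+|y-y'|)^{-\gamma}(1+|\Phi|)^{-2d-2}.
\]
With $t=|\pm r\pm r'|$ we have $|\Phi|\ge||y-y'|-t|$ and $1+t\le(1+|y-y'|)(1+|\Phi|)$. This proves \eqref{cone}.
\end{proof}

We record three elementary facts. For both values of $t$ in \eqref{cone} we have $|z-z'|\le t+||y-y'|-t|$, so
\begin{equation}\label{crude}
|\ip|\lesssim(rr')^\gamma(1+|z-z'|)^{-\gamma}.
\end{equation}
Next, the supports show that
\begin{equation}\label{vanish}
\ip=0\qquad\text{unless}\qquad\big||y-y'|-r\big|\le r'+\tfrac12.
\end{equation}
Finally, let $y\in Y\subset\Z^d$ and $T\ge1$, and let $\mathcal T$ be a list of numbers in $[0,T]$ with $O(1)$ entries in each unit interval. Then
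\begin{equation}\label{count}
\sum_{y'\in Y}\sum_{t\in\mathcal T}\omega(|y-y'|-t)\lesssim\#\{y'\in Y:|y'-y|\le2T\}.
\end{equation}
Indeed, the inner sum is always $O(1)$, and it is $O(|y-y'|^{-d-1})$ when $|y-y'|>2T$. The latter $y'$ contribute $O(1)$ in total, and the right side is at least $1$.

\subsection*{A further reduction}
Dividing $a$ and $c$ by $2^j$, we may assume that $j=0$. Thus $|c|\le1$ on $\cE^0$. The set $\cE^0$ is the disjoint union of the products $Y_i\times R_{i,k}$, where
\[
Y_i=\{y:b(y)=2^{-i}\},\qquad R_{i,k}=\{r\in\cR_k:a(r)=2^i\}.
\]
When $d=3$, our hypothesis on $a$ and $b$ implies that at most one value of $i$ occurs. Let $S_{i,k}$ be the set of sparse points in $Y_i\times R_{i,k}$.

Let $L$ be the least integer with $2^L\ge u^3$; note that $L\ge3$. Sort the pairs $(i,k)$ into $2L^2$ classes according to the residues of $i$ and $k$ modulo $L$, and according to whether $k<L$ or $k\ge L$. Let $S$ be the union of the sets $S_{i,k}$ over one class. For $z\in S_{i,k}\subset S$, define
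\[
I(z)=\sum_{\substack{z'\in S\setminus S_{i,k}\\ r'\in\cR_k}}|\ip|,\qquad II(z)=\sum_{\substack{z'\in S\\ r'<2^k}}|\ip|.
\]
Then, with $(i,k)$ running over the class,
\begin{equation}\label{split}
\|G_S\|_2^2\le\sum_{(i,k)}\|G_{S_{i,k}}\|_2^2+2\sum_{z\in S}\big(I(z)+II(z)\big).
\end{equation}
In the next three lemmas $(i,k)$ is fixed and $\lambda=2^k$.

\subsection*{Comparable radii}
The following lemma is the heart of the proof.

\begin{lemma}\label{key}
$\|G_{S_{i,k}}\|_2^2\lesssim u^{\frac2{d+1}}\lambda^{d-1}\#S_{i,k}$.
\end{lemma}

\begin{proof}
Let
\[
M_y(s)=\#\{y'\in Y_i:|y'-y|\le s\},\qquad N_r(s)=\#\{r'\in R_{i,k}:|r'-r|\le s\}.
\]
By \eqref{sparse}, every $z\in S_{i,k}$ satisfies
\begin{equation}\label{MN}
M_y(s)N_r(s)\le us,\qquad1\le s\le8\lambda.
\end{equation}
Put $n=\lceil u^{2/(d+1)}\rceil$, so that $un^{-\gamma}\le n$. List $R_{i,k}$ in increasing order and cut it into consecutive blocks of $n$ radii, the last possibly shorter. By the triangle inequality we may treat the odd and the even blocks separately, so we assume that the radii of the points of $S_{i,k}$ lie in blocks of one parity.

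By the Cauchy--Schwarz inequality and \eqref{onerad}, the points with radii in one block give a function whose squared $L^2$ norm is $\lesssim n\lambda^{d-1}$ times the number of these points. Summed over the blocks, this is the bound we want.

It remains to sum \eqref{cone} over the pairs $z,z'\in S_{i,k}$ with radii in different blocks. A whole block lies between such radii, so
\begin{equation}\label{apart}
n\le|r-r'|\le\lambda,\qquad N_r(|r-r'|)\ge n.
\end{equation}
We will show that the sum is $\lesssim un^{-\gamma}\lambda^{d-1}\#S_{i,k}$, which suffices.

For the terms with $t=r+r'$, fix $z$ and sum over $z'$. By \eqref{count}, \eqref{MN} and \eqref{apart}, and because $\gamma\ge1$, the result is
\[
\lesssim\lambda^{d-1}\lambda^{-\gamma}M_y(8\lambda)\lesssim\lambda^{d-1}\,\frac{u\lambda^{1-\gamma}}{n}\le\lambda^{d-1}un^{-\gamma}.
\]

For the terms with $t=|r-r'|$, let $s$ be the power of $2$ with $2s<t\le4s$. These terms are symmetric in $z$ and $z'$, so at the cost of a factor $2$ we keep only the ordered pairs with $N_r(s)\le N_{r'}(s)$. The intervals $[r-s,r+s]$ and $[r'-s,r'+s]$ are disjoint and lie in $[r-8s,r+8s]$. Together with \eqref{apart}, this gives
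\begin{equation}\label{double}
N_r(8s)\ge2N_r(s),\qquad N_r(8s)\ge n,\qquad n\le4s\le2\lambda.
\end{equation}
Fix $z$, and let $s_1<s_2<\cdots$ be the powers of $2$ satisfying \eqref{double}. By \eqref{count} and \eqref{MN}, the $z'$ belonging to the scale $s_\nu$ contribute
\[
\lesssim\lambda^{d-1}s_\nu^{-\gamma}M_y(8s_\nu)\lesssim\lambda^{d-1}\,\frac{un^{1-\gamma}}{N_r(8s_\nu)}.
\]
Since $s_{\nu+3}\ge8s_\nu$, we have
\[
N_r(8s_{\nu+3})\ge2N_r(s_{\nu+3})\ge2N_r(8s_\nu).
\]
Hence $\sum_\nu1/N_r(8s_\nu)\le6/n$, and the total for $z$ is again $\lesssim\lambda^{d-1}un^{-\gamma}$.
\end{proof}

We turn to different products with the same $k$. The weights $2^{l-j}$ in the definition of $w_j$ keep them far apart.

\begin{lemma}\label{I}
For $z\in S_{i,k}$ we have $I(z)\lesssim\lambda^{d-1}$.
\end{lemma}

\begin{proof}
The sum is empty if $d=3$, so let $d\ge4$, that is, $\gamma\ge3/2$. Suppose that $z'\in S_{i',k}$ gives a nonzero term. Then $|i-i'|\ge L$, and $1\le|z-z'|\le8\lambda$ by \eqref{vanish}. The box $Q(z,|z-z'|)$ contains both $(y,r')$ and $(y',r)$, and one of these lies in $\cE^{|i-i'|}$. By \eqref{sparse},
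\[
u^3\le2^{|i-i'|}\le u|z-z'|,
\]
so $|z-z'|\ge u^2$. Using \eqref{crude} and \eqref{sparse} on the dyadic shells $s/2<|z-z'|\le s$, we find
\[
I(z)\lesssim\lambda^{d-1}\sum_{\substack{s\text{ dyadic}\\ u^2\le s\le8\lambda}}us\cdot s^{-3/2}\lesssim\lambda^{d-1}.\qedhere
\]
\end{proof}

\subsection*{Incomparable radii}

\begin{lemma}\label{II}
For $z\in S_{i,k}$ we have $II(z)\lesssim\lambda^{d-1}$.
\end{lemma}

\begin{proof}
By the definition of the classes, only radii $r'\in\cR_{k'}$ with $L\le k'\le k-L$ occur. In particular $\lambda/2\le r\pm r'\le4\lambda$.

Let $d=3$. All the centers $y'$ lie in $Y_i$, and $r'\le2^{1-L}\lambda$. So \eqref{cone}, \eqref{count} and \eqref{MN} give
\[
II(z)\lesssim2^{-L}\lambda\,M_y(8\lambda)\lesssim2^{-L}u\lambda^2\le\lambda^2.
\]

For $d\ge4$ we argue as in \cite[\S4]{hns}. Fix $k'$ and let $\lambda'=2^{k'}$. By \eqref{crude} each term is $\lesssim(\lambda')^\gamma$, and by \eqref{vanish} it vanishes unless $y'$ lies in the annulus $||y'-y|-r|\le3\lambda'$. Cover this annulus by $O((\lambda/\lambda')^{d-1})$ cubes of diameter $\lambda'$. The points $z'\in S$ with $r'\in\cR_{k'}$ and $y'$ in a given cube all lie in the box of size $\lambda'$ about any one of them. By \eqref{sparse} there are at most $u\lambda'$ such points. Therefore
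\[
II(z)\lesssim\lambda^{d-1}\sum_{k'\ge L}u\,2^{k'(1-\gamma)}\lesssim\lambda^{d-1}u\,2^{-L/2}\le\lambda^{d-1}.\qedhere
\]
\end{proof}

\subsection*{Conclusion of the proof}
Inserting Lemmas \ref{key}, \ref{I} and \ref{II} into \eqref{split} gives
\[
\|G_S\|_2^2\lesssim u^{\frac2{d+1}}\mu(S)
\]
for each class. There are $2L^2\lesssim(\log u)^2$ classes, and the corresponding sets $S$ partition $S^0(u)\subset\cE^0$. The Cauchy--Schwarz inequality now yields Lemma \ref{L2}, and with it Proposition \ref{main} and Theorems \ref{thm3} and \ref{thm4}.\qed

\end{document}
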